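\documentclass[lettersize,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,braket,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\CS}{\mathrm{CS}}
\allowdisplaybreaks

\begin{document}
\title{On the Size of Quantum Shares: Polynomially Many Qubits Suffice for All Slices and Almost All Access Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A message is encoded into $N$ quantum storage systems, so that every authorized subset of the systems recovers it and every other subset learns nothing. The structure is a $k$-slice if larger sets are authorized, smaller sets are not, and the sets of size $k$ are assigned arbitrarily. For slices near $k=N/2$, and for almost all access structures, the known codes have size $2^{\widetilde O(\sqrt N)}$. It is shown that polynomial size suffices. Every $k$-slice has a code for one bit with perfect security, decoding error $\epsilon$, and $O(k^5\log^9(N/\epsilon))$ qubits per system. If no unauthorized set is larger than an authorized set by more than $w$, then $N^{w+O(1)}\mathrm{polylog}(1/\epsilon)$ qubits suffice. This covers almost all access structures. The same bound holds for a quantum message whenever no-cloning permits a code at all. As a consequence, there are erasure patterns that a non-stabilizer code corrects with polynomially many qubits, while every stabilizer code needs $2^{N/2-O(\log N)}$. The quantum problem is solved by way of a secure storage problem for a classical message. In that problem, randomness is aligned so that any $k$ systems confine it to a line, and a small quantum system turns the parity of a function along this line into the presence or absence of a zero eigenvalue.
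\end{abstract}

\section{Introduction}
Quantum erasure codes are best understood when any $K$ of the $N$ storage systems must suffice for decoding. For a general family of decoding sets, the problem becomes quantum secret sharing \cite{CGL,Gottesman,Smith}, or distributed quantum storage \cite{SJ_storage}. A code exists if and only if no two decoding sets are disjoint. What is not understood is how large the systems must be.

Much of what is known comes from a classical problem. Since erased systems cannot carry information about a recoverable quantum message, one first stores a \emph{classical} message securely against the erased systems, and then runs the encoder in superposition. Smith \cite{Smith} showed that this works for linear codes. Sun and Jafar developed it into a method for finding storage capacities \cite{SJ_storage}, and extended it to assisted storage, where the optimal codes come from aligning shared randomness across the storage systems and separately stored assistance systems \cite{SJ_EA}. Linear codes, however, are exponentially large. Nir \cite{Nir} recently showed that size $2^{N/2+o(N)}$ is attainable for every access structure, which matches the counting bound \cite{BGW} that holds for almost all of them.

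Non-linear codes do better, and the central case is that of a \emph{slice}, in which only the sets of one size $k$ are assigned freely. Slices are the building block of the non-linear schemes for general access structures \cite{LV,ABNPP}. Using the conditional disclosure protocols of \cite{LVW}, a $k$-slice can be realized with shares of $2^{\widetilde O(\sqrt{k\log N})}$ bits \cite{ABFNP}. Beimel and Farr\`as \cite{BF} obtained $2^{\widetilde O(\sqrt N)}$ for almost all access structures. \c{C}akan, Goyal, Liu-Zhang and Ribeiro \cite{CGLR} carry such bounds over to quantum messages when every authorized set is a strict majority. To our knowledge, it has remained open whether these problems admit polynomial size, with either classical or quantum shares.

The closest work is a recent preprint \cite{CDSQ} on two-party conditional disclosure of secrets with polynomial randomness and quantum communication. It is applied there to forbidden graph access structures, i.e., to $k=2$, and it is what suggested to us that quantum shares might be this small. We have not compared our construction with its proof. The two may overlap in the two-party case, and we claim nothing new for $k=2$.

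This work answers the question for quantum shares. Every slice, and almost every access structure, has a code of polynomial size for a classical message. Every slice that respects no-cloning has one for a quantum message. Security is perfect and the decoding error can be exponentially small. The worst case over \emph{all} access structures is not settled here.

As in \cite{SJ_EA}, we pose a classical-message problem with decodability and security constraints, and translate its solution by a coherent encoding. Our code for that problem uses an assistance system that is quantum and depends non-linearly on the randomness. In outline, the encoder draws a random point and stores an MDS code of it. A set $A$ of $k$ systems then knows the point up to a line, whose direction identifies $A$. A polynomial attaches a sign to each of $T$ points of the line, such that the product of the signs tells whether $A$ is authorized. The assistance system carries just one sign, that of the true point, as the relative phase on one edge of a $T$-cycle. Since $A$ does not know which point is the true one, it sees the average over all edges. This average is singular exactly when $A$ is authorized. A weak signal is visible in the kernel of a singular state, and is hidden by a non-singular one.

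Several ingredients are borrowed. Reading a polynomial from its values on a random line is the idea behind instance hiding \cite{BeaverF} and the algorithm of Cook and Mertz \cite{CM}. The average edge state is a signed cycle Laplacian, as in Kitaev's propagation Hamiltonian \cite{KSV}. The amplification step is the polarization of \cite{SV,Watrous}, and the passage to perfect security is in the spirit of \cite{BIVW}.

\subsection{Notation}
Let $[N]=\{1,\dots,N\}$ and $A^c=[N]\setminus A$, and write $Y_A=(Y_n:n\in A)$. Logarithms are to base $2$ unless written $\ln$. The field with $q$ elements is $\F_q$. The trace distance is $\frac12\|\rho-\sigma\|_1$, and $\|\cdot\|$ is the Euclidean or operator norm. Constants in $O(\cdot)$ are absolute, and $\widetilde O(\cdot)$ hides polylogarithmic factors. Throughout, $N\ge2$ and $0<\epsilon\le1/2$.

\section{Problem Statement}
\subsection{Preliminaries}
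An \emph{access structure} $\Gamma$ is a family of subsets of $[N]$, closed under supersets, with $[N]\in\Gamma$ and $\emptyset\notin\Gamma$. Its members are \emph{authorized}. It is \emph{no-cloning} if $A\in\Gamma$ implies $A^c\notin\Gamma$. It is a \emph{$k$-slice}, $1\le k\le N$, if it contains every set of size above $k$ and no set of size below $k$. Its \emph{width} is
\begin{align}
w(\Gamma)\triangleq\max\Big(0,\ \max_{U\notin\Gamma}|U|-\min_{A\in\Gamma}|A|\Big).
\end{align}
The structures of width $0$ are exactly the slices. The \emph{size} of a code is the largest number of qubits in one storage system, where a classical bit counts as a qubit.

\subsection{Problem Formulation: $\QS(\Gamma)$}
The message is a qubit $Q_0$, in an arbitrary pure state $\varphi_{RQ_0}$ with a reference $R$. A $\QS(\Gamma)$ code with error $\epsilon$ consists of a CPTP encoder from $Q_0$ to $Q_1\dots Q_N$, and a CPTP decoder from $Q_A$ to $\widehat Q_0$ for each $A\in\Gamma$. It must meet two constraints for every $\varphi$.
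\begin{enumerate}
\item Decodability: for $A\in\Gamma$, the state of $R\widehat Q_0$ is within trace distance $\epsilon$ of $\varphi$.
\item Security: for $U\notin\Gamma$, the state of $RQ_U$ equals $\varphi_R\otimes\omega_U$, where $\omega_U$ does not depend on $\varphi$.
\end{enumerate}

\subsection{Problem Formulation: $\CS(\Gamma)$}
Here the message $y$ is classical, and is one bit unless stated otherwise. A $\CS(\Gamma)$ code with error $\epsilon$ assigns to each $y$ a state $\rho^y$ of the quantum storage systems $Y_1\dots Y_N$, subject to the following.
\begin{enumerate}
\item Decodability: each $A\in\Gamma$ has a measurement on $Y_A$ that returns $y$ with probability at least $1-\epsilon$, for every $y$.
\item Security: for $U\notin\Gamma$, the reduced state $\rho^y_{Y_U}$ does not depend on $y$.
\end{enumerate}
No-cloning is not required in this problem.

Two standard tools are used. Set $r\triangleq\lceil\log(N+1)\rceil$. Shamir's scheme \cite{Shamir} splits a message of at most $r$ bits into at most $N$ shares of $r$ bits each, such that any $h$ shares determine it and fewer than $h$ are independent of it. For $h=0$ we simply give the message to everyone.

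The second tool is composition \cite{BL}. Suppose $y$ is mapped at random to $(x_1,\dots,x_M)$, and each $x_i$ is encoded separately into a state $\rho_i^{x_i}$. The result is $\sum_x\Pr(x\mid y)\bigotimes_i\rho_i^{x_i}$. For a set $U$, let $\mathcal I$ collect the indices $i$ for which the reduced state of $\rho_i^{x_i}$ on $U$ depends on $x_i$. By inspection of the sum,
\begin{align}
\text{if the law of $x_{\mathcal I}$ does not depend on $y$, then neither does the state of $U$.}\label{eq:comp}
\end{align}
Decoding errors of the components add up by the union bound.

\section{Results}
\subsection{Codes of Polynomial Size}
\begin{theorem}\label{thm:main}
Let $\Gamma$ be an access structure on $[N]$ of width $w$, and let $\ell\triangleq(w+1)\log N+\log(1/\epsilon)$. The following codes exist, each with error $\epsilon$ and perfect security.
\begin{enumerate}
\item[] {\bf Case 1:} If $\Gamma$ is a $k$-slice, a $\CS(\Gamma)$ code of size $O(k^5\ell^{9})$.
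\item[] {\bf Case 2:} For any $\Gamma$, a $\CS(\Gamma)$ code of size $O(N^{w+5}\ell^{10})$.
\item[] {\bf Case 3:} If $\Gamma$ is no-cloning, a $\QS(\Gamma)$ code of size $O(N^{w+6}\ell^{10})$.
\end{enumerate}
\end{theorem}
The proof is in Section \ref{sec:main}.

\begin{corollary}\label{cor:all}
As $N\to\infty$, all but a vanishing fraction of the access structures on $[N]$ have a $\CS$ code of size $O(N^9\log^{10}(N/\epsilon))$.
\end{corollary}
\begin{proof}
Korshunov \cite{Korshunov} proved that all but a vanishing fraction of the monotone families on $[N]$ have no member of size less than $N/2-2$ (see also \cite{BF}). The map $\Gamma\mapsto\{A:A^c\notin\Gamma\}$ is a bijection on access structures. Hence all but a vanishing fraction also have no unauthorized set of size more than $N/2+2$. These structures have $w\le4$, and Case 2 applies.
\end{proof}

For even $N$, call $\Gamma$ \emph{balanced} if it is an $(N/2)$-slice containing exactly one set from each complementary pair of $(N/2)$-sets. Balanced structures are no-cloning. With $C_N\triangleq\binom{N}{N/2}$, there are $2^{C_N/2}$ of them. Call a code a \emph{stabilizer code} if its encoder takes the maximally entangled state of $RQ_0$ to a pure or mixed stabilizer state on qubits. This includes CSS codes and subsystem stabilizer codes.

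\begin{theorem}\label{thm:stab}
Every balanced structure has a $\QS$ code with error $\epsilon$ on $O(N^7\log^{10}(N/\epsilon))$ qubits in total. For all but a vanishing fraction of balanced structures, every stabilizer code that meets the decodability constraint with error below $1/4$ uses more than $\frac14\sqrt{C_N}=\Omega(2^{N/2}/N^{1/4})$ qubits in total.
\end{theorem}
The proof is in Section \ref{sec:stab}. We make several comments on these results.
\begin{enumerate}
\item Comparison: for $k$-slices, the size drops from $2^{\widetilde O(\sqrt{k\log N})}$ \cite{ABFNP} to a polynomial in $k\log N$. For almost all structures it drops from $2^{\widetilde O(\sqrt N)}$ \cite{BF} to a polynomial in $N$. The price is that shares are quantum and decoding may fail, with a probability that can be made $2^{-N}$ at polynomial cost.
\item Erasure correction: the lower bound in Theorem \ref{thm:stab} does not use security. It therefore separates stabilizer from non-stabilizer codes exponentially for the plain task of correcting a prescribed family of erasures.
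\item Description length: a code on polynomially many qubits can serve a structure with an exponentially long description, because the amplitudes and the decoders depend on the whole structure. We bound storage only, and make no claim on running time.
\item Large width: when $w$ is of order $N$, Theorem \ref{thm:main} does not improve on known bounds \cite{Nir}.
\end{enumerate}

\subsection{Translating a Code from $\CS$ to $\QS$}
The translation in \cite{SJ_EA} needs linearity, which our codes lack. We use the following substitute.
\begin{lemma}\label{lem:translate}
Let $\Gamma$ be no-cloning. If $\CS(\Gamma)$ has a code of size $S\ge1$ and error $\epsilon^2/(8N^2)$, then $\QS(\Gamma)$ has a code of size $O(NS)$ and error $\epsilon$.
\end{lemma}
This lemma is a tool, and we claim no novelty for it. It combines the coherent coset encoding of \cite{Smith,SJ_EA}, the idea of handing the purification of a private code to the receiver \cite{SY,ABMSV}, and the quantum one-time pad \cite{AMTW} as used in \cite{CGLR}. A proof is given in Section \ref{sec:translate}.

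\section{Examples}
\subsection{$N=4$, $k=1$: A Sign Product Seen as a Kernel}\label{ex:1}
Label four storage systems by $\bm v\in\{0,1\}^2$, and suppose every receiver also holds a qutrit $B$. We want system $(1,1)$ to learn much less than the other three. The task itself is trivial, but it shows the mechanism.

Draw $\bm z\in\F_4^2$ and $j\in\mathbb Z_3$ uniformly. Let $t_j=\xi^j$, where $\xi$ generates $\F_4^*$. System $\bm v$ stores $\bm\tau=\bm z+t_j\bm v$, which is independent of $j$. Fix an $\F_2$-linear map $\pi:\F_4\to\F_2$ with $\pi(1)=1$, and prepare $B$ in the state
\begin{align}
\big(\ket j-\sigma\ket{j+1}\big)/\sqrt2,\qquad \sigma=(-1)^{\pi(t_jz_1z_2)}.
\end{align}
Given $\bm\tau$, each value of $j$ determines $\bm z$, and hence a sign $\sigma_j$. Since $\sum_jt_j=\sum_jt_j^2=0$ and $\sum_jt_j^3=1$,
\begin{align}
\sum_jt_j(\tau_1+t_jv_1)(\tau_2+t_jv_2)=v_1v_2,\qquad\text{so}\qquad\sigma_0\sigma_1\sigma_2=(-1)^{v_1v_2}.
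\end{align}
The state of $B$ given $\bm\tau$ is the average of the three edge states. Its eigenvalues are $(0,\frac12,\frac12)$ if $v_1v_2=0$, and $(\frac16,\frac16,\frac23)$ if $v_1v_2=1$.

To send $y=1$, replace $B$ by the maximally mixed state with a small probability $\eta$. A system with $v_1v_2=0$ then sees, with probability $\eta/3$, an outcome that is impossible under $y=0$. System $(1,1)$ sees a change of $\chi^2$-divergence only $\eta^2/2$. With many more than $1/\eta$ and many fewer than $1/\eta^2$ repetitions, the former systems decode and the latter learns almost nothing.

\subsection{$N=4$, $w=1$: Reducing the Width}
Let $\Gamma$ have minimal sets $\{1,2\}$ and $\{1,3,4\}$. The $2$-slice that agrees with $\Gamma$ on pairs wrongly accepts $\{2,3,4\}$. To exclude this set, count the indices $n$ for which $A\cup\{n\}$ is an authorized set of size at least $3$. For each $n$, this condition on $A\setminus\{n\}$ is a slice. The count is $2$ for $\{1,2\}$, and $4$ for the authorized triples, but only $1$ for $\{2,3,4\}$. So $\Gamma$ is obtained by requiring both the $2$-slice and a count of at least $2$.

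\section{Proof of Lemma \ref{lem:translate}}\label{sec:translate}
Let $\rho^0,\rho^1$ be the given code and $\epsilon'=\epsilon^2/(8N^2)$. Purify $\rho^u$ as $\ket{\chi_u}_{FY_1\dots Y_N}$, with $F$ of at most $NS$ qubits. Set $\ket{\psi_u}=\ket u_E\ket{\chi_u}$, where $E$ is a qubit. Define the isometry
\begin{align}
V\ket x=2^{-(N-1)/2}\sum_{u_1\oplus\dots\oplus u_N=x}\ket{\psi_{u_1}}\otimes\dots\otimes\ket{\psi_{u_N}}.\label{eq:V}
\end{align}
Storage system $n$ receives $Y_n$ from every one of the $N$ blocks, and also $EF$ from block $n$. Fix $A\in\Gamma$ and any $n\in A$. The decoder has three steps.
\begin{enumerate}
\item Block $n$. Since $A^c\notin\Gamma$, the states $\chi_0$ and $\chi_1$ have the same reduced state on $Y_{A^c}$. Hence some unitary on $FY_A$ maps $\ket{\chi_1}$ to $\ket{\chi_0}$. Applying it controlled on $E$ maps $\ket{\psi_u}$ to $\ket u_E\ket{\chi_0}$.
\item Each block $i\ne n$. Let $\{M_0,M_1\}$ be the decoding measurement of $A$. Apply the isometry $D=\sum_{u}\sqrt{M_u}\otimes\ket u_{W_i}$ to $Y_A$. The inner product of $D\ket{\psi_u}$ with $\ket{\psi_u}\ket u$ is $\bra{\psi_u}\sqrt{M_u}\ket{\psi_u}\ge1-\epsilon'$, because $\sqrt{M_u}\ge M_u$. So the two vectors are at distance at most $\sqrt{2\epsilon'}$. The two error vectors, for $u=0,1$, are orthogonal because of $E$. Thus the isometries $\ket u\mapsto D\ket{\psi_u}$ and $\ket u\mapsto\ket{\psi_u}\ket u$ differ by at most $\sqrt{2\epsilon'}$ in operator norm.
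\item Add every $W_i$ modulo $2$ to the qubit $E$ of block $n$, and output that qubit.
\end{enumerate}
If the second isometry of step 2 is used in all $N-1$ blocks, then \eqref{eq:V} becomes
\begin{align}
\ket x_E\otimes\ket{\chi_0}\otimes\bigotimes_{i\ne n}\Big(\frac1{\sqrt2}\sum_{u}\ket{\psi_u}\ket u_{W_i}\Big),
\end{align}
and recovery is exact. The actual decoder therefore errs by at most $(N-1)\sqrt{2\epsilon'}$ in trace distance, also in the presence of $R$.

For security, apply $X^{e}Z^{e'}$ to $Q_0$ before $V$, where $e,e'$ are independent uniform bits. Store $e$ and $e'$ with two further copies of the $\CS(\Gamma)$ code. For $U\notin\Gamma$, the state of these two copies on $U$ does not depend on $(e,e')$. Averaging over $(e,e')$ then replaces $\varphi_{RQ_0}$ by $\varphi_R\otimes I/2$, which gives perfect security. An authorized set decodes $e,e'$ and undoes the Pauli operator. The total error is at most $(N-1)\sqrt{2\epsilon'}+2\epsilon'\le\epsilon$, and each system holds $O(NS)$ qubits.\hfill\qed

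\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
For Case 1, let $\Gamma$ be a $k$-slice, and let $\mathcal U$ be its family of unauthorized sets of size exactly $k$. We first build a code with classical storage systems $Y_1,\dots,Y_N$ and one quantum assistance system $B$, available to every receiver. Only sets of size $k$ are considered until Section \ref{sec:remove}, where $B$ is removed.

\subsection{Aligning the Randomness along Lines}
Let $\alpha_1,\dots,\alpha_N$ be distinct elements of $\F_{2^r}$, and set
\begin{align}
m\triangleq kr,\qquad T\triangleq m+1,\qquad q\triangleq2^{\lceil\log T\rceil}.
\end{align}
Using a basis of $\F_{2^r}$ over $\F_2$, identify the polynomials of degree less than $k$ over $\F_{2^r}$ with row vectors in $\F_2^m$. Evaluation at $\alpha_n$ is then a matrix ${\bf G}_n\in\F_2^{m\times r}$. Let $\bm g_n\in\F_2^r$ represent $\alpha_n^k$. For a $k$-set $A$, let $\bm v_A\in\F_2^m$ represent the polynomial $\prod_{n\in A}(X+\alpha_n)+X^k$, whose degree is less than $k$. Three facts follow.
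\begin{enumerate}
\item ${\bf G}_A\triangleq({\bf G}_n:n\in A)\in\F_2^{m\times m}$ is invertible, by interpolation.
\item $\bm v_A{\bf G}_n=\bm g_n$ for $n\in A$, since the product vanishes at $\alpha_n$.
\item Distinct $k$-sets $A$ have distinct $\bm v_A$.
\end{enumerate}
From now on, regard these binary matrices and vectors as having entries in $\F_q$. The three facts remain true.

Fix distinct $t_0,\dots,t_m\in\F_q$, indexed by $\mathbb Z_T$. The encoder draws $\bm z\in\F_q^m$ and $j\in\mathbb Z_T$, uniformly and independently, and stores
\begin{align}
Y_n=\bm z{\bf G}_n+t_j\bm g_n\in\F_q^r,\qquad n\in[N].\label{eq:Y}
\end{align}
For a $k$-set $A$ we have $Y_A=(\bm z+t_j\bm v_A){\bf G}_A$. So $Y_A$ is equivalent to
\begin{align}
\bm\tau\triangleq\bm z+t_j\bm v_A,\label{eq:tau}
\end{align}
which is uniform and independent of $j$. Given $\bm\tau$, the randomness lies on the line $\bm z=\bm\tau+t_j\bm v_A$, as the characteristic is $2$.

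Define a homogeneous polynomial of degree $m$, and interpolation weights, by
\begin{align}
P(\bm z,t)\triangleq\sum_{U\in\mathcal U}\ \prod_{i=1}^m\big(z_i+(1+v_{U,i})\,t\big),\qquad
c_j\triangleq\prod_{j'\ne j}(t_j-t_{j'})^{-1}.
\end{align}
Fix an $\F_2$-linear map $\pi:\F_q\to\F_2$ with $\pi(1)=1$, and set $\sigma(\bm z,j)\triangleq(-1)^{\pi(c_jP(\bm z,t_j))}$.

\begin{lemma}\label{lem:sign}
For every $k$-set $A$ and every $\bm\tau\in\F_q^m$, the product $\prod_{j\in\mathbb Z_T}\sigma(\bm\tau+t_j\bm v_A,j)$ equals $-1$ if $A\in\mathcal U$, and $+1$ otherwise.
\end{lemma}
\begin{proof}
The polynomial $p(t)=P(\bm\tau+t\bm v_A,t)$ has degree at most $m$. By homogeneity, its coefficient of $t^m$ is $P(\bm v_A,1)$. By Lagrange interpolation on $m+1$ points, this coefficient also equals $\sum_jc_jp(t_j)$. The factor $v_{A,i}+1+v_{U,i}$ is $1$ if $v_{A,i}=v_{U,i}$, and $0$ otherwise. Hence $P(\bm v_A,1)$ is $1$ if $A\in\mathcal U$, and $0$ otherwise. Apply $\pi$ to the sum.
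\end{proof}

\subsection{The Assistance System}
The system $B$ has basis $\{\ket j:j\in\mathbb Z_T\}$. We need the following property of signed cycles.

\begin{lemma}\label{lem:cycle}
Let $T\ge2$ and $\sigma_j\in\{\pm1\}$ for $j\in\mathbb Z_T$. Put $\ket{d_j}=\ket j-\sigma_j\ket{j+1}$ and $\omega=\frac1{2T}\sum_j\ket{d_j}\bra{d_j}$. If $\prod_j\sigma_j=1$, then $\omega$ is singular. If $\prod_j\sigma_j=-1$, then $\omega$ is invertible and $\tr\omega^{-1}=T^3/2$.
\end{lemma}
\begin{proof}
Let $s_0=1$ and $s_{j+1}=s_j\sigma_j$ for $0\le j<T$. Then $s_j\ket{d_j}=s_j\ket j-s_{j+1}\ket{j+1}$, and the sum telescopes:
\begin{align}
\sum_{j=0}^{T-1}s_j\ket{d_j}=\Big(1-\prod_j\sigma_j\Big)\ket0.
\end{align}
If the product is $1$, the $T$ vectors $\ket{d_j}$ are dependent, so $\omega$ is singular. If it is $-1$, then $\ket0$ is a combination of the $\ket{d_j}$ with coefficients $\pm\frac12$. Starting the cycle elsewhere shows the same for every basis vector. So the matrix ${\bf D}$ with columns $\ket{d_j}$ is invertible, and all entries of ${\bf D}^{-1}$ are $\pm\frac12$. Since $\omega={\bf D}{\bf D}^\dagger/(2T)$, we get $\tr\omega^{-1}=2T\cdot T^2/4$.
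\end{proof}

Fix $\eta\in(0,1)$. A \emph{sample} for a bit $u$ consists of $Y_1,\dots,Y_N$ from \eqref{eq:Y} together with $B$. If $u=0$, then $B$ is prepared in the state
\begin{align}
\big(\ket j-\sigma(\bm z,j)\ket{j+1}\big)/\sqrt2.
\end{align}
If $u=1$, the same is done, except that with probability $\eta$, independently of everything else, $B$ is replaced by $I/T$.

Consider a $k$-set $A$. By \eqref{eq:tau}, it holds a uniform $\bm\tau$, and the state of $B$ given $\bm\tau$ is
\begin{align}
\omega_{\bm\tau}\quad\text{if }u=0,\qquad\qquad(1-\eta)\,\omega_{\bm\tau}+\eta I/T\quad\text{if }u=1.\label{eq:two}
\end{align}
Here $\omega_{\bm\tau}$ is the matrix of Lemma \ref{lem:cycle} with $\sigma_j=\sigma(\bm\tau+t_j\bm v_A,j)$. By Lemma \ref{lem:sign} there are two possibilities.
\begin{enumerate}
\item $A\notin\mathcal U$. Then $\omega_{\bm\tau}$ has a unit kernel vector, which $A$ can compute from $\bm\tau$. Projection on this vector succeeds with probability $0$ if $u=0$, and $\eta/T$ if $u=1$.
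\item $A\in\mathcal U$. The two states in \eqref{eq:two} commute. Hence the two states of $Y_AB$ are probability distributions in a common eigenbasis. If $\mu_1,\dots,\mu_T>0$ are the eigenvalues of $\omega_{\bm\tau}$, then for every $\bm\tau$ the $\chi^2$-divergence of the second state from the first is
\begin{align}
\sum_{i=1}^T\frac{\eta^2(1/T-\mu_i)^2}{\mu_i}=\eta^2\Big(\frac{\tr\omega_{\bm\tau}^{-1}}{T^2}-1\Big)\le\frac{\eta^2T}{2}.\label{eq:chi}
\end{align}
Since $\bm\tau$ has the same law under both values of $u$, this bound also holds for $Y_AB$.
\end{enumerate}

\subsection{Amplification and Perfect Security}
\begin{lemma}\label{lem:assisted}
There are states $\rho^0,\rho^1$ of $Y_1\dots Y_NB$, classical on $Y_1\dots Y_N$, with the following properties. Every $k$-set $A\notin\mathcal U$ decodes $y$ from $\rho^y_{Y_AB}$ with error at most $\epsilon$. Every $U\in\mathcal U$ has $\rho^0_{Y_UB}=\rho^1_{Y_UB}$. Each of $Y_1,\dots,Y_N,B$ has $O(k^4\log^8(N/\epsilon))$ qubits.
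\end{lemma}
\begin{proof}
Choose
\begin{align}
J=\big\lceil k\log(3N)+\log(2/\epsilon)\big\rceil,\qquad\lambda=\big\lceil\ln(2J/\epsilon)\big\rceil,\qquad\eta=\frac1{\lambda T^2},\qquad L=\lambda^2T^3.
\end{align}

{\it Step 1: Repetition.} Let $\beta^u$ be the state of $L$ independent samples for $u$. A $k$-set $A\notin\mathcal U$ outputs $1$ if any of the $L$ projections succeeds. It errs with probability at most $(1-\eta/T)^L\le e^{-\lambda}$. For $U\in\mathcal U$, use \eqref{eq:chi} and the fact that $1+\chi^2$ is multiplicative over products. The divergence is at most $e^{L\eta^2T/2}-1=e^{1/2}-1<1$. By Cauchy--Schwarz,
\begin{align}
\big\|\beta^0_{Y_UB}-\beta^1_{Y_UB}\big\|_1\le1.\label{eq:half}
\end{align}

{\it Step 2: Parity.} Let $\gamma^y$ be the average of $\beta^{u_1}\otimes\dots\otimes\beta^{u_J}$ over all bits with $u_1\oplus\dots\oplus u_J=y$. The decoding error is at most $Je^{-\lambda}\le\epsilon/2$. The difference is $\Delta\triangleq\gamma^0-\gamma^1=2^{1-J}(\beta^0-\beta^1)^{\otimes J}$. Let $\mathcal V$ be the family of all subsets of members of $\mathcal U$. By \eqref{eq:half}, and because partial traces do not increase the trace norm,
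\begin{align}
\|\Delta_{Y_SB}\|_1\le2^{1-J}\qquad\text{for all }S\in\mathcal V.\label{eq:small}
\end{align}

{\it Step 3: Removing the leakage.} Let $\mathcal E_n$ be the channel that replaces $Y_n$ by the maximally mixed state. These channels commute and are idempotent. For $S\subset[N]$, define
\begin{align}
\Delta^{S}\triangleq\prod_{n\in S}(\mathrm{id}-\mathcal E_n)\prod_{n\notin S}\mathcal E_n\,(\Delta),\qquad\text{so that}\qquad\Delta=\sum_{S\subset[N]}\Delta^S.
\end{align}
Each $\Delta^S$ is Hermitian and traceless. Its partial trace over $Y_n$ vanishes for $n\in S$. Also $\|\Delta^S\|_1\le2^{|S|}\|\Delta_{Y_SB}\|_1$. Put $\Lambda\triangleq\sum_{S\in\mathcal V}\Delta^S$, and write $\Lambda=\Lambda_+-\Lambda_-$ for its positive and negative parts. They have a common trace $\theta$, and by \eqref{eq:small},
\begin{align}
\theta=\tfrac12\|\Lambda\|_1\le2^{-J}\sum_{i=0}^k\binom Ni2^i\le2^{-J}(3N)^k\le\epsilon/2.
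\end{align}
Define
\begin{align}
\rho^0\triangleq\frac{\gamma^0+\Lambda_-}{1+\theta},\qquad\rho^1\triangleq\frac{\gamma^1+\Lambda_+}{1+\theta}.
\end{align}
These are states. They are classical on $Y_1\dots Y_N$, since $\Lambda$, and hence $\Lambda_\pm$, is block diagonal in the standard basis of these systems. Their difference is $\sum_{S\notin\mathcal V}\Delta^S/(1+\theta)$. If $U\in\mathcal U$ and $S\notin\mathcal V$, then $S$ has an element outside $U$, so $\Delta^S$ vanishes when $Y_{U^c}$ is traced out. Thus $\rho^0_{Y_UB}=\rho^1_{Y_UB}$. The decoders of Step 2 now err with probability at most $\epsilon/2+\theta\le\epsilon$.

Finally, each system consists of $JL$ registers of at most $r\log q$ qubits. With $\ell_0=\log(N/\epsilon)$, we have $J,T=O(k\ell_0)$ and $\lambda,r,\log q=O(\ell_0)$. Therefore $JLr\log q=O(k^4\ell_0^8)$.
\end{proof}

\subsection{Proof of Case 1: Removing the Assistance}\label{sec:remove}
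There is a family $\mathcal C$ of at most $\lceil3k\ln N\rceil$ subsets of $[N]$, such that every $k$-set meets some $C\in\mathcal C$ in exactly one element. To see this, put each element into $C$ independently with probability $1/k$. A given $k$-set meets $C$ exactly once with probability $(1-1/k)^{k-1}\ge1/e$. It fails for all of $\lceil3k\ln N\rceil$ independent choices with probability less than $N^{-k}$, and the union bound applies.

The code for $y$ has the following independent parts. First, $y$ is stored by Shamir's scheme with threshold $k+1$. Second, for each $C\in\mathcal C$, draw uniform bits subject to $x_1\oplus x_2\oplus x_3=y$, and store them as follows.
\begin{enumerate}
\item $x_1$ is given to every system in $C$.
\item $x_2$ is stored in the systems outside $C$ by Shamir's scheme with threshold $k-1$.
\item $x_3$ is stored using Lemma \ref{lem:assisted}. The encoder samples the classical values $Y_1,\dots,Y_N$ from $\rho^{x_3}$, and gives $Y_n$ to system $n$. It then prepares, for every system in $C$, an independent copy of the state of $B$ conditioned on these values. This is possible because the encoder knows that state.
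\end{enumerate}
A $k$-set $A$ with $|A\cap C|=1$ holds exactly $\rho^{x_3}_{Y_AB}$ from the last item.

{\it Decodability.} Sets of size above $k$ use the first part. An authorized $k$-set picks $C$ with $|A\cap C|=1$. It obtains $x_1$ and $x_2$ exactly, and $x_3$ with error at most $\epsilon$.

{\it Security.} Let $U\notin\Gamma$, so that $|U|\le k$. The first part reveals nothing. Fix $C\in\mathcal C$. If $U\cap C=\emptyset$, then $x_1$ is hidden. If $|U\setminus C|<k-1$, then $x_2$ is hidden. Otherwise $|U|=k$ and $|U\cap C|=1$, so $U\in\mathcal U$, and $x_3$ is hidden by Lemma \ref{lem:assisted}. In each case, the other two bits are independent of $y$. Security follows from \eqref{eq:comp}.

The size is $|\mathcal C|\cdot O(k^4\ell_0^8)=O(k^5\ell_0^9)$, and $\ell_0=\ell$ for a slice.\hfill\qed

\subsection{Proof of Case 2: Reducing the Width}
Reductions from general structures to slices go back to \cite{LV}. We need one whose cost is polynomial for fixed width. Let $w\ge1$ and $a\triangleq\min_{A\in\Gamma}|A|$. Unauthorized sets have size at most $a+w$, and $1\le a\le N-2$. Let $\Gamma_0$ be the $a$-slice that agrees with $\Gamma$ on sets of size $a$. For $n\in[N]$, define an access structure on $[N]\setminus\{n\}$ by
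\begin{align}
\Gamma_n\triangleq\big\{A\subset[N]\setminus\{n\}:\ |A|\ge a,\ A\cup\{n\}\in\Gamma\big\}.
\end{align}
Its authorized sets have size at least $a$, and its unauthorized sets have size at most $a+w-1$. So $w(\Gamma_n)\le w-1$.

\begin{lemma}\label{lem:width}
Let $\nu(A)$ be the number of $n\in[N]$ with $A\setminus\{n\}\in\Gamma_n$. Then $A\in\Gamma$ if and only if $A\in\Gamma_0$ and $\nu(A)\ge N-a$.
\end{lemma}
\begin{proof}
Let $A\in\Gamma$. Then $A\in\Gamma_0$, and every $n\notin A$ is counted in $\nu(A)$. This suffices if $|A|=a$. If $|A|>a$, then every $n\in A$ is counted as well, so $\nu(A)=N$.

Now let $A\notin\Gamma$. If $|A|\le a$, then $A\notin\Gamma_0$. If $|A|>a$, then no $n\in A$ is counted, so $\nu(A)\le N-|A|<N-a$.
\end{proof}

We build codes for messages $y\in\F_{2^r}$ recursively, keeping $r$ fixed. A slice is handled by applying Case 1 to each of the $r$ bits. For $w\ge1$, write $y=x_0+x'$ with $x_0$ uniform. Split $x'$ into Shamir shares $x_1,\dots,x_N$ with threshold $N-a$. Encode $x_0$ for $\Gamma_0$, and encode $x_n$ recursively for $\Gamma_n$.

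By Lemma \ref{lem:width}, an authorized set obtains $x_0$ and at least $N-a$ shares. For an unauthorized set, either $x_0$ is hidden or all but fewer than $N-a$ of the shares are hidden. It is therefore secure by \eqref{eq:comp}.

The recursion uses at most $1+N+\dots+N^w\le2N^w$ slices, each on between $2$ and $N$ systems. Give each one-bit slice code the error $\epsilon/(2rN^w)$. The total error is then at most $\epsilon$, and the size is $2rN^w\cdot O(N^5\ell^9)=O(N^{w+5}\ell^{10})$.\hfill\qed

\subsection{Proof of Case 3}
Apply Case 2 with error $\epsilon^2/(8N^2)$, which changes $\ell$ by at most a constant factor. Then apply Lemma \ref{lem:translate}.\hfill\qed

\section{Proof of Theorem \ref{thm:stab}}\label{sec:stab}
The upper bound is Case 3 with $w=0$, summed over the $N$ systems. The lower bound is a counting argument of the kind used for span programs \cite{BGW}.

First, one encoder cannot serve two different balanced structures with error below $1/4$. Otherwise some set $A$ and its complement could both decode. Let $\Phi$ be the projector on the maximally entangled state of two qubits. Running both decoders on the encoding of $\Phi_{RQ_0}$ gives a state of $R\widehat Q_0\widehat Q_0'$ in which $\Phi_{R\widehat Q_0}$ and $\Phi_{R\widehat Q_0'}$ each have expectation above $3/4$. This is impossible, since
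\begin{align}
\|\Phi_{R\widehat Q_0}+\Phi_{R\widehat Q_0'}\|\le1+\|\Phi_{R\widehat Q_0}\Phi_{R\widehat Q_0'}\|=3/2.
\end{align}

Next, let $n=\lfloor\sqrt{C_N}/4\rfloor$. A stabilizer code with at most $n$ qubits can be padded to exactly $n$. Its encoder is determined by the $N$ system sizes and by a stabilizer state on $n+1$ qubits. That state is specified by $n+1$ signed Pauli operators, some of which may be the identity. So the number of encoders is at most
\begin{align}
(n+1)^N\,2^{(2n+3)(n+1)}\le2^{C_N/8+O(\sqrt{C_N}+N^2)}.
\end{align}
This is a vanishing fraction of the $2^{C_N/2}$ balanced structures.\hfill\qed

\section{Conclusion}
With quantum storage systems, every slice and almost every access structure can be realized at polynomial size. For no-cloning structures of bounded width, the message may be quantum, and the resulting erasure codes can be exponentially shorter than all stabilizer codes. Some questions remain.
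\begin{enumerate}
\item Does every access structure have a code of polynomial, or even subexponential, size? Composing slices by formulas cannot give polynomial size in general \cite{ABNPP}, so a further idea is needed.
\item Can the decoding error be made zero at polynomial size? Our method makes security exact but not decodability.
\item Do slices require superpolynomial size with classical shares? If so, Theorem \ref{thm:main} would separate quantum from classical shares.
\item Corollary \ref{cor:all} concerns a classical message. Its analogue for a quantum message would follow from Case 3 if almost all no-cloning structures were shown to have bounded width.
\end{enumerate}

\end{document}
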